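\documentclass{amsart}
\usepackage{fullpage,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\length}{\operatorname{length}}
\let\leq\leqslant \let\geq\geqslant
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\title{Milnor--Wood height inequalities over function fields and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a height inequality of $abc$ type for varieties of any dimension over the function field of a complex curve. Its coefficient is a topological invariant of one complex fibre, namely the best constant in a Milnor--Wood inequality. We deduce the height form of the geometric Bombieri--Lang conjecture for every variety with a big line bundle whose class is bounded in the sense of Gromov. This includes all aspherical varieties with word-hyperbolic fundamental group. For curves, we obtain the $1+\varepsilon$ theorem of McQuillan and Yamanoi with a square-root error term.

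The proof rests on two topological facts. A Milnor--Wood inequality for closed surfaces persists for bordered surfaces, up to a multiple of the boundary length. Moreover, its constant does not increase when a fibre is replaced by a punctured neighbourhood of a degenerate fibre.

The first fact also yields a Second Main Theorem and a big Picard theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be a smooth projective complex curve with function field $K$. Let $X$ be a smooth, projective, geometrically connected variety over $K$, and let $D\subset X$ be a simple normal crossing divisor, possibly empty. When $K_X+D$ is big, Vojta's conjectures \cite{Voj98} predict that the height of a general algebraic point is controlled by its discriminant and by the number of places at which it meets $D$. For rational points and $D=\emptyset$, this is the height form of the geometric Bombieri--Lang conjecture \cite[Conjecture 2.7]{Xie26}. We show that such a bound can be forced by the topology of a single complex fibre.

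We fix a smooth projective model $\pi:\cX\to B$ of $X$, the closure $\cD$ of $D$, and a finite set $S\subset B$. By resolution of singularities, we may assume that $\cD+\pi^{-1}(S)_{\rm red}$ has simple normal crossings, and that $\cX$ and all strata of $\cD$ are smooth over $B\setminus S$. The fibre of $(\cX,\cD)$ over a point of $B\setminus S$ is denoted by $(F,D_F)$. Its diffeomorphism type does not depend on the point.

A point $P\in X(\overline K)\setminus D$ corresponds to a map $f:\Gamma\to\cX$, where $\Gamma$ is a smooth projective curve of some degree $n$ over $B$. For $\alpha\in H^2(\cX,\R)$ we put
\[
h_\alpha(P)=\frac{\langle\alpha,f_*[\Gamma]\rangle}{n},\qquad
d(P)=\frac{\deg \operatorname{Ram}(\Gamma/B)}{n},\qquad
N^{(1)}_D(P)=\frac{\# f^{-1}(\cD)}{n}.
\]
We also fix an ample line bundle $A$ on $\cX$. The height $h_A$ is bounded below by a positive constant.

The topological invariant that we need is defined as follows. For a surface $\Sigma$ with components $\Sigma_i$, set $\chi_-(\Sigma)=\sum_i\max(0,-\chi(\Sigma_i))$. Let $E$ be a simple normal crossing divisor in a complex manifold $Y$. A \emph{test surface} is a continuous map $f:\Sigma\to Y$ from a closed oriented surface such that $f^{-1}(E)$ is finite. We write $\Sigma^\circ=\Sigma\setminus f^{-1}(E)$. The \emph{Milnor--Wood norm} $\|\alpha\|_E$ of a class $\alpha\in H^2(Y,\R)$ is the least $M\geq0$ such that
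\[
|\langle\alpha,f_*[\Sigma]\rangle|\leq M\,\chi_-(\Sigma^\circ)
\]
for all test surfaces, and it is $+\infty$ if there is no such $M$. The classes of finite norm form a vector space.

When $E=\emptyset$ we drop the subscript. In that case, a class represented by a singular cocycle bounded by $c$ has norm at most $2c$, because a closed surface has simplicial volume $2\chi_-$ \cite{Gro82}. Thus bounded classes have finite norm.

\subsection{A Milnor--Wood height inequality}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\alpha\in H^2(\c X,\R)$ be a class whose restriction to $F$ has finite norm $M=\|\alpha|_F\|_{D_F}$. Then there is a constant $C$ such that, for every $P\in X(\overline K)\setminus D$,
\[
|h_\alpha(P)|\leq M\bigl(d(P)+N^{(1)}_D(P)\bigr)+C\sqrt{h_A(P)}.
\]
\end{theorem}

There is no exceptional set and no restriction on the degree of $P$. Nothing is assumed about the degenerate fibres.

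\begin{remark}
The order of the error term cannot be improved in general. On an elliptic surface with zero section $O$ and a section $Q$ of positive canonical height, the class $\alpha=[Q]-[O]$ has $M=0$. As $k\to\infty$, the height $|h_\alpha(kQ)|$ grows linearly in $k$, while $h_A(kQ)$ grows quadratically.
\end{remark}

\begin{remark}
For curves, Vojta \cite{Voj91} bounded the canonical height by $(2+\varepsilon)d(P)+O(1)$. The conjectured coefficient $1+\varepsilon$ was obtained by McQuillan and by Yamanoi \cite{Yam04}; see \cite{Gas09}.

In higher dimension, the geometric Bombieri--Lang conjecture is known for varieties with ample cotangent bundle \cite{Nog81}, where there is also an inequality for algebraic points \cite{Mor95}. It is known for hyperbolic fibre spaces that are hyperbolically embedded along their degenerate fibres \cite{Nog85}. It is also known for varieties finite over abelian varieties, by the work of Xie--Yuan \cite{XY23} and Gao surveyed in \cite{Xie26}. Topological methods were brought into the subject by Parshin \cite{Par90}.

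For a fixed complex variety, hyperbolicity was derived from boundedness properties of a K\"ahler or big class in \cite{Gro91,BDET24}, and the Green--Griffiths--Lang conjecture for surfaces was recently proved in \cite{GGL26}. In a family there is a further difficulty, described in \cite{Xie26}: the area of a section may concentrate over the degenerate fibres. We deal with it by means of Theorem~\ref{thm:degenerate} below.
\end{remark}

\begin{remark}
We do not settle the conjectures for all varieties of general type. On a simply connected manifold with $E=\emptyset$, every non-zero class has infinite norm. Nor do we know whether our results extend to all K\"ahler hyperbolic fibres in the sense of \cite{Gro91}. In several of the examples below, boundedness of heights can also be extracted from the theorems just quoted. What is new is that a topological condition on one fibre suffices, and that it provides an explicit coefficient in every dimension.
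\end{remark}

\subsection{Examples}

\begin{example}\label{ex:curves}
Let $F$ be a curve with $\chi(F\setminus D_F)<0$. A test surface induces a proper map $\Sigma^\circ\to F\setminus D_F$. The degree inequality of Kneser for punctured surfaces (see \cite{Gro82}) gives $|\deg f|\cdot|\chi(F\setminus D_F)|\leq\chi_-(\Sigma^\circ)$. Hence $\|K_F+D_F\|_{D_F}=1$.
\end{example}

\begin{example}\label{ex:hyperbolic}
Every class of degree two in the real cohomology of a word-hyperbolic group is bounded \cite{Min01}. Therefore, if $F$ is aspherical and $\pi_1(F)$ is word-hyperbolic, all classes in $H^2(F,\R)$ have finite norm. This applies whenever $F$ is homotopy equivalent to a closed Riemannian manifold of negative curvature.
\end{example}

\begin{example}
The K\"ahler class of a Hermitian symmetric space of non-compact type is bounded \cite{DT87,CO03}. Hence the Toledo class of any representation of $\pi_1(F)$ into its automorphism group has finite norm. For a compact quotient of the $m$-ball one gets $\|K_F\|\leq(m+1)/2$.

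Similarly, the vertical Euler class of a bundle of hyperbolic surfaces has norm at most $1$ \cite{Mor88}. So $\|K_F\|\leq\dim F$ for an iterated Kodaira fibration.
\end{example}

\begin{example}
When $E=\emptyset$, pulling back by a continuous map does not increase the norm. Consequently, a projective manifold with a generically finite morphism to one of the varieties above carries a big line bundle of finite norm.
\end{example}

\subsection{Two applications}

\subsubsection{The geometric Bombieri--Lang conjecture}

\begin{theorem}\label{thm:BL}
\leavevmode
\begin{enumerate}
\item Suppose that $X$ carries a big line bundle $L$ with $\|c_1(L)|_F\|_{D_F}<\infty$. Then there are a proper closed subset $Z\subset X$ and a constant $C$ such that
\[
h_A(P)\leq C\bigl(d(P)+N^{(1)}_D(P)+1\bigr)\qquad\text{for all }P\in X(\overline K)\setminus(Z\cup D).
\]
\item Suppose that $D=\emptyset$ and that one fibre of $\pi$ over $B\setminus S$ carries a K\"ahler class of finite norm. Then $h_A(P)\leq C(d(P)+1)$ for all $P\in X(\overline K)$.
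\end{enumerate}
\end{theorem}

Since $d(P)=0$ on $X(K)$, the rational points outside $Z$ have bounded height when $D=\emptyset$. For general $D$, the same holds for points that are integral outside a fixed finite set of places. In (2), the K\"ahler class need be neither rational nor invariant under monodromy. By Example~\ref{ex:hyperbolic}, part (2) applies to every family of aspherical varieties with word-hyperbolic fundamental group.

\subsubsection{The $1+\varepsilon$ theorem with a square-root error term}
In \cite{Yam04,Gas09} the following inequality is stated with an error term $\varepsilon h+O_\varepsilon(1)$.

\begin{theorem}\label{thm:curves}
Suppose that $X$ is a curve and that $K_X+D$ is ample. Let $h_{K_X+D}$ be an associated height. There is a constant $C$ such that, for all $P\in X(\overline K)\setminus D$,
\[
h_{K_X+D}(P)\leq d(P)+N^{(1)}_D(P)+C\sqrt{d(P)+N^{(1)}_D(P)+1}.
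\]
\end{theorem}

\subsection{An isoperimetric inequality for classes of finite norm}
Theorem~\ref{thm:main} is proved by cutting $\Gamma$ into pieces lying over discs of $B$. The cuts are chosen by the length--area method of Ahlfors \cite{Ahl35}, which also underlies \cite{Yam04}. The next statement controls each piece.

\begin{theorem}\label{thm:isoperimetric}
Let $Y$ be a Hermitian complex manifold, $E\subset Y$ a simple normal crossing divisor and $Q\subset Y$ a compact set. Let $\omega$ be a smooth closed real $2$-form with $M=\|[\omega]\|_E<\infty$. There is a constant $C$ with the following property. Let $\Sigma$ be a compact oriented surface, possibly with boundary, and let $f:\Sigma\to Y$ be a Lipschitz map such that $f(\partial\Sigma)\subset Q\setminus E$ and $f^{-1}(E)$ is finite. Then
\[
\Bigl|\int_\Sigma f^*\omega\Bigr|\leq M\,\chi_-(\Sigma^\circ)+C\length(f|_{\partial\Sigma}),
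\qquad\text{where }\Sigma^\circ=\Sigma\setminus f^{-1}(E).
\]
\end{theorem}

\subsection{The norm near a degenerate fibre}
To apply Theorem~\ref{thm:isoperimetric} over a disc centred at a point of $S$, we need the following result. Its proof combines the decomposition theorem with an averaging argument over $\Z$, in the spirit of Gromov's treatment of amenable groups \cite{Gro82}.

\begin{theorem}\label{thm:degenerate}
Let $\Delta\subset B$ be a disc which meets $S$ only at its centre $0$. Put $\cX_\Delta=\pi^{-1}(\Delta)$ and $\cX^*=\pi^{-1}(\Delta\setminus\{0\})$. For every $\alpha\in H^2(\cX_\Delta,\R)$,
\[
\|\alpha|_{\cX^*}\|_{\cD\cap\cX^*}=\|\alpha|_F\|_{D_F}.
\]
\end{theorem}

\subsection{A Second Main Theorem}
Theorem~\ref{thm:isoperimetric} also applies to transcendental curves. For a class of finite norm on a fixed projective pair, it gives a Second Main Theorem with truncation level one. When the class is big, a big Picard theorem follows (Theorem~\ref{thm:SMT}).

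\subsection{Organization of the paper}
Sections~\ref{sec:iso} and~\ref{sec:degenerate} establish Theorems~\ref{thm:isoperimetric} and~\ref{thm:degenerate}. They are combined in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}. The two applications are derived in Section~\ref{sec:applications}, and Section~\ref{sec:SMT} treats transcendental curves.

\section{An isoperimetric inequality for classes of finite norm}\label{sec:iso}

\subsection{Adapted charts}
Surfaces may be disconnected and may have corners. A chart $V\subset Y$ is \emph{adapted to $E$} if it is a unit polydisc, relatively compact in a larger coordinate polydisc, in which $E$ is a possibly empty union of coordinate hyperplanes. On such a chart, a smooth closed $2$-form $\omega$ has a bounded primitive $\beta$.

\begin{lemma}\label{lem:cone}
Every Lipschitz loop $\ell$ in $V\setminus E$ bounds a Lipschitz map of the disc to $V$ which sends at most one point to $E$. The integral of $\omega$ over this disc is at most $\sup|\beta|\cdot\length(\ell)$ in absolute value.
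\end{lemma}

\begin{proof}
Take the cone $se^{i\theta}\mapsto s\,\ell(\theta)$. Only its vertex can lie on $E$, and the estimate follows from Stokes' formula.
\end{proof}

The point of this lemma is that the cost of filling a loop does not depend on how often the loop winds around $E$.

\subsection{Closing up the boundary}

\begin{proof}[Proof of Theorem~\ref{thm:isoperimetric}]
We first make some choices that do not depend on $f$. All implied constants below depend only on these choices and on $\omega$.

Choose finitely many adapted charts and $\delta>0$ such that every path of length at most $6\delta$ starting in $Q$ lies in one of the charts. Choose a finite set $G_0\subset Y\setminus E$ such that every point of $Q$ is at distance less than $\delta$ from $G_0$. Whenever $p,q\in G_0$ are at distance less than $3\delta$, join them by a path in $Y\setminus E$ of length less than $3\delta$. This is possible because $E$ has real codimension two. For $p=q$ we take the constant path. We obtain a finite graph $G$ with a map to $Y\setminus E$.

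Let $\Lambda$ be the kernel of the map $Z_1(G,\Z)\to H_1(Y,\Z)$, where $Z_1$ denotes the group of $1$-cycles. Fix a basis $z_1,\dots,z_r$ of $\Lambda$. Each $z_k$ is a sum of closed edge paths which together bound a Lipschitz map $S_k\to Y$, where $S_k$ is a compact oriented surface without closed components. By general position, we may assume that only finitely many points of $S_k$ are sent to $E$.

\emph{Step 1: short loops.} Fill each boundary loop of $\Sigma$ of length less than $\delta$ by a disc as in Lemma~\ref{lem:cone}. This does not increase $\chi_-(\Sigma^\circ)$, and it changes the integral by $O(\length(f|_{\partial\Sigma}))$. Closed components satisfy the required inequality by the definition of $M$. We may therefore assume that $\Sigma$ has no closed component and that each boundary loop has length at least $\delta$. Then $\partial\Sigma$ can be divided into $m\leq2\delta^{-1}\length(f|_{\partial\Sigma})$ arcs whose images have length at most $\delta$.

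\emph{Step 2: moving the boundary to $G$.} Join the image of each division point to a point of $G_0$ by a path in $Y\setminus E$ of length less than $\delta$. The points of $G_0$ attached to the two ends of an arc are at distance less than $3\delta$, so they are joined by an edge of $G$. The arc, the two paths and this edge form a loop of length less than $6\delta$, which we fill by Lemma~\ref{lem:cone}.

The $m$ resulting discs form a collar of $\partial\Sigma$. After adding the collar we have a surface $\Sigma_1$ whose boundary consists of closed edge paths, with $m$ edges in total. We have
\[
\chi(\Sigma_1^\circ)\geq\chi(\Sigma^\circ)-m,\qquad \int_{\Sigma_1}\omega=\int_\Sigma\omega+O(m).
\]

\emph{Step 3: closing up.} The boundary of $\Sigma_1$ defines a cycle $z\in\Lambda$. Write $z=\sum n_kz_k$; then $\sum|n_k|=O(m)$. Let $\Sigma_2$ be the disjoint union of $\Sigma_1$ and of $|n_k|$ copies of each $S_k$, oriented so that these copies contribute $-n_kz_k$ to the boundary.

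The boundary of $\Sigma_2$ has $O(m)$ edges, and its total chain is zero. Its edges can thus be grouped into pairs which run over the same edge of $G$ in opposite directions. Gluing these pairs gives a closed oriented surface $\widehat\Sigma$ with a Lipschitz map to $Y$, and this is a test surface. Gluing $e$ pairs of edges lowers the Euler characteristic by at most $e$. Also, $\widehat\Sigma$ has $O(m)$ components, since every component of $\Sigma_2$ contains a boundary edge. Each component has Euler characteristic at most $2$, so
\[
\chi_-(\widehat\Sigma^\circ)\leq-\chi(\widehat\Sigma^\circ)+O(m)\leq-\chi(\Sigma^\circ)+O(m)\leq\chi_-(\Sigma^\circ)+O(m).
\]
Finally, $\int_{\widehat\Sigma}\omega=\int_\Sigma\omega+O(m)$. Applying the definition of $M$ to $\widehat\Sigma$ completes the proof.
\end{proof}

\section{The norm near a degenerate fibre}\label{sec:degenerate}

We use the notation of Theorem~\ref{thm:degenerate} and write $X_0=\pi^{-1}(0)_{\rm red}$.

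\subsection{The homology of the punctured neighbourhood}
Let $X_0'$ be the smooth locus of $X_0$ with $\cD$ removed. A \emph{tube} is the boundary of a small normal disc bundle of $X_0'$ over a loop in $X_0'$. It is a torus in $\cX^*\setminus\cD$, and it is null-homologous in $\cX_\Delta$. Its meridian has non-zero winding number around $0\in\Delta$.

\begin{lemma}\label{lem:homology}
The space $H_2(\cX^*,\Q)$ is spanned by the image of $H_2(F,\Q)$ and the classes of tubes.
\end{lemma}

\begin{proof}
We use the decomposition theorem \cite[Th\'eor\`eme 6.2.5]{BBD82} for the projective morphism $\pi$, whose source is smooth. Over a curve it states that
\[
R\pi_*\Q\simeq\bigoplus_i j_*\mathcal R^i[-i]\ \oplus\ \mathcal S.
\]
Here $j:B\setminus S\to B$ is the inclusion, $\mathcal R^i$ is the local system with fibre $H^i(F,\Q)$, and $\mathcal S$ is a complex supported on $S$. Consequently
\[
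H^2(\cX_\Delta,\Q)\simeq H^0(\Delta,j_*\mathcal R^2)\oplus H^2(\mathcal S_0).
\]
The first summand injects into $H^2(F,\Q)$, and the second restricts to zero on $\cX^*$. So a class on $\cX_\Delta$ which vanishes on $F$ vanishes on $\cX^*$. Dually, $H_2(F,\Q)$ and $H_2(\cX^*,\Q)$ have the same image in $H_2(\cX_\Delta,\Q)$.

It remains to show that tubes span the kernel of $H_2(\cX^*,\Q)\to H_2(\cX_\Delta,\Q)$. The open set $W=\cX^*\cup X_0'$ is the complement in $\cX_\Delta$ of an analytic subset of complex codimension at least two. Hence $H_2(W)=H_2(\cX_\Delta)$. The claim now follows from the Gysin sequence
\[
H_1(X_0')\longrightarrow H_2(\cX^*)\longrightarrow H_2(W),
\]
whose first arrow sends a loop to its tube.
\end{proof}

\subsection{The infinite cyclic cover}

\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
Put $M=\|\alpha|_F\|_{D_F}$. Since $F\subset\cX^*$, the norm on $\cX^*$ is at least $M$. To prove the reverse inequality we may assume that $M<\infty$.

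Let $\widetilde\cX\to\cX^*$ be the infinite cyclic cover induced by the universal cover of $\Delta\setminus\{0\}$, and let $T$ generate its deck group. Together with the preimage of $\cD$, it is homeomorphic to $(F,D_F)\times\R^2$. Projecting to $F$, we see that the pull-back of $\alpha$ to $\widetilde\cX$ has norm at most $M$.

Let $f:\Sigma\to\cX^*$ be a connected test surface. If it lifts to $\widetilde\cX$, it satisfies the desired inequality. Assume that it does not lift. Then $\Sigma$ has positive genus, so $\chi_-(\Sigma^\circ)=-\chi(\Sigma^\circ)$.

By Lemma~\ref{lem:homology}, there is an integer $k\geq1$ and a disjoint union $\Sigma'$ of $k$ copies of $\Sigma$ and of suitably oriented tubes, such that $[\Sigma']$ lies in the image of $H_2(F,\Z)$. Tubes have Euler characteristic zero and miss $\cD$. They pair trivially with $\alpha$, because $\alpha$ is defined on $\cX_\Delta$. Therefore
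\begin{equation}\label{eq:tubes}
\langle\alpha,[\Sigma']\rangle=k\langle\alpha,[\Sigma]\rangle,\qquad \chi(\Sigma'^\circ)=k\,\chi(\Sigma^\circ).
\end{equation}
Moreover, no component of $\Sigma'$ lifts to $\widetilde\cX$. So the induced cover $\widetilde\Sigma\to\Sigma'$ has no compact component.

Choose a smooth proper function $u:\widetilde\Sigma\to\R$ with $u\circ T=u+1$. After adding a constant, we may assume that $0$ is a regular value and that no point of $\gamma=u^{-1}(0)$ is sent to the preimage of $\cD$. For $N\geq1$ put $W_N=u^{-1}([0,N])$. We orient $\gamma$ so that $\partial W_N=T^N\gamma-\gamma$.

In the exact sequence
\[
H_2(\widetilde\cX,\Z)\longrightarrow H_2(\cX^*,\Z)\stackrel{\partial}{\longrightarrow}H_1(\widetilde\cX,\Z)
\]
of the cyclic cover, one has $\partial[\Sigma']=[\gamma]$. As $[\Sigma']$ comes from $F$, the curve $\gamma$ is null-homologous in $\widetilde\cX$. It therefore bounds a map $\Sigma_0\to\widetilde\cX$ from a compact oriented surface. By general position, only finitely many points of $\Sigma_0$ are sent to the preimage of $\cD$. Consider the closed test surface
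\[
\Sigma_N=\Sigma_0\cup W_N\cup(-T^N\Sigma_0)\longrightarrow\widetilde\cX.
\]
The two caps cancel after projection to $\cX^*$, so $\Sigma_N$ projects to the class $N[\Sigma']$. Furthermore,
\[
\chi(\Sigma_N^\circ)=N\chi(\Sigma'^\circ)+2\chi(\Sigma_0^\circ).
\]
Every component of $W_N$ has non-empty boundary and is thus attached to a cap. Hence the number of components of $\Sigma_N$ is bounded independently of $N$, and $\chi_-(\Sigma_N^\circ)\leq-N\chi(\Sigma'^\circ)+O(1)$. By \eqref{eq:tubes} and the bound for the norm on $\widetilde\cX$,
\[
Nk\,|\langle\alpha,[\Sigma]\rangle|\leq M\bigl(Nk\,\chi_-(\Sigma^\circ)+O(1)\bigr).
\]
We divide by $Nk$ and let $N\to\infty$.
\end{proof}

\section{Proof of the main Theorem}\label{sec:main}

Represent $\alpha$ by a smooth closed form $\omega$. We measure lengths in $\cX$ with a K\"ahler form $\omega_A\in c_1(A)$. Let $f:\Gamma\to\cX$ correspond to $P$, let $n$ be the degree of $\Gamma$ over $B$, and put
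\[
\mathcal A=\int_\Gamma f^*\omega_A=n\,h_A(P).
\]
Implied constants in this section do not depend on $P$. Since $h_A$ is bounded below by a positive constant, we have $n=O(\sqrt{n\mathcal A})$.

\subsection{Cutting the curve}
Choose coordinate discs $\Delta_j=\{|t_j|<3\}\subset B$, for $1\leq j\leq J$, such that the smaller discs $\{|t_j|<1\}$ cover $B$. We require that each point of $S$ be the centre of one of the $\Delta_j$ and lie in no other. For radii $r_j\in(1,2)$ put
\[
B_j=\{|t_j|\leq r_j\}\setminus\bigcup_{i<j}\{|t_i|<r_i\}.
\]
For a general choice of radii, the circles $|t_j|=r_j$ are pairwise transverse and no three of them meet. These properties, and the topological types of the $B_j$, are unchanged by small perturbations. We fix intervals $I_j\subset(1,2)$ of positive length such that this is so whenever $r_j\in I_j$ for all $j$. The $B_j$ are then compact surfaces with corners. They cover $B$ and have disjoint interiors.

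Let $\ell_j(r)$ be the length of $f$ along the preimage in $\Gamma$ of the circle $|t_j|=r$. Over $\Delta_j$, write $f^*\omega_A=\lambda^2\,d\mu$, where $d\mu$ is the pull-back of the Euclidean area form of $t_j$. The preimage of $\{1<|t_j|<2\}$ has $\mu$-area $3\pi n$. By the Cauchy--Schwarz inequality,
\[
\int_{I_j}\ell_j(r)\,dr\leq\int_{1<|t_j|<2}\lambda\,d\mu\leq\sqrt{3\pi n\mathcal A}.
\]
We can therefore choose $r_j\in I_j$ with $\ell_j(r_j)=O(\sqrt{n\mathcal A})$, in such a way that the circles avoid the branch points of $\Gamma\to B$ and the images of the points of $f^{-1}(\cD)$.

Let $\Gamma_j\subset\Gamma$ be the preimage of $B_j$. Let $R_j$ be the degree of the part of the ramification divisor lying in $\Gamma_j$, and let $N_j=\#(\Gamma_j\cap f^{-1}(\cD))$. The Riemann--Hurwitz formula gives $-\chi(\Gamma_j^\circ)=-n\chi(B_j)+R_j+N_j$. Since $\Gamma_j$ has $O(n)$ components,
\begin{equation}\label{eq:pieces}
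\chi_-(\Gamma_j^\circ)\leq R_j+N_j+O(n),\qquad \length(f|_{\partial\Gamma_j})=O(\sqrt{n\mathcal A}).
\end{equation}

We claim that, for every $j$,
\begin{equation}\label{eq:claim}
\Bigl|\int_{\Gamma_j}f^*\omega\Bigr|\leq M(R_j+N_j)+O(\sqrt{n\mathcal A}).
\end{equation}
Summing over $j$ and dividing by $n$ then proves Theorem~\ref{thm:main}.

\subsection{Pieces over regular discs}
Suppose that $\Delta_j$ does not meet $S$. Over $\Delta_j$ the pair $(\cX,\cD)$ is homeomorphic to $(F,D_F)\times\Delta_j$, so $\alpha$ has norm $M$ there. We apply Theorem~\ref{thm:isoperimetric} with $Y=\pi^{-1}(\Delta_j)$ and $Q=\pi^{-1}\{|t_j|\leq2\}$. Together with \eqref{eq:pieces}, this gives \eqref{eq:claim}.

\subsection{Pieces over degenerate discs}
Suppose that the centre $0$ of $\Delta_j$ belongs to $S$. It is an interior point of $B_j$. We use the notation of Section~\ref{sec:degenerate}, and we modify $\Gamma_j$ so that it avoids $X_0$. Cover $X_0$ by finitely many charts contained in $\pi^{-1}(\Delta_j)$ and adapted to $X_0+\cD$, chosen independently of $P$.

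Let $p\in\Gamma$ lie over $0$, with ramification index $e_p$. Choose one of these charts $V$ containing $f(p)$. In its coordinates,
\[
X_0=\{z_1\cdots z_k=0\},\qquad \cD=\{z_{k+1}\cdots z_l=0\}.
\]
The orders $\nu_i=\operatorname{ord}_p(z_i\circ f)$, for $i\leq k$, satisfy $\sum\nu_i\leq e_p$. Let $U_p$ be a small closed disc around $p$ which is mapped into $V$ and contains no other point of $f^{-1}(X_0\cup\cD)$. Consider the loop
\[
\ell_p(\theta)=\bigl(\tfrac12e^{i\nu_1\theta},\dots,\tfrac12e^{i\nu_k\theta},\tfrac12,\dots,\tfrac12\bigr),
\]
which has length $O(e_p)$.

There is a Lipschitz map from an annulus to $V\setminus X_0$ which joins $f|_{\partial U_p}$ to $\ell_p$ and sends at most one point to $\cD$. To construct it, we treat the two groups of coordinates separately.
\begin{itemize}
\item In the first $k$ coordinates, the two loops have the same winding numbers. They are therefore homotopic in a product of punctured discs.
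\item In the remaining coordinates, cut the annulus along a radial segment and send that segment to a path avoiding $\{z_{k+1}\cdots z_l=0\}$. Then fill the resulting loop by Lemma~\ref{lem:cone}.
\end{itemize}

Replace each $U_p$ by this annulus, and call the resulting surface $\Gamma_j'$. It maps to $\cX^*$. Stokes' formula in $V$ shows that the replacement at $p$ changes the integral of $\omega$ by the integral of a bounded primitive along $\ell_p$, which is $O(e_p)$. It increases $\chi_-$ of the punctured surface by at most $2$. Since $\sum_pe_p=n$, we obtain
\[
\int_{\Gamma_j'}\omega=\int_{\Gamma_j}f^*\omega+O(n),\qquad
\chi_-(\Gamma_j'^\circ)\leq R_j+N_j+O(n),\qquad
\length(\partial\Gamma_j')=O(\sqrt{n\mathcal A}).
\]

The boundary of $\Gamma_j'$ avoids $\cD$ and lies in a compact set $Q\subset\cX^*$ that does not depend on $P$. Indeed, we may take for $Q$ the union of the tori $\{|z_i|=\frac12\text{ for all }i\}$ of our charts and of the preimage of
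\[
\{|t_j|\leq2\}\cap\bigcup_i\{1\leq|t_i|\leq2\}.
\]
This last set does not contain $0$, because $0\notin\Delta_i$ for $i\neq j$.

By Theorem~\ref{thm:degenerate}, the class $\alpha$ has norm $M$ on $\cX^*$. Theorem~\ref{thm:isoperimetric}, applied to $\Gamma_j'$ with $Y=\cX^*$, now gives \eqref{eq:claim}. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Bounds for heights}\label{sec:applications}

We use the following elementary fact. If $a,b\geq0$ and $h\leq a+b\sqrt h$, then $h\leq2a+b^2$.

\begin{proof}[Proof of Theorem~\ref{thm:BL}]
(1) Extend $L$ to a line bundle on $\cX$. By Kodaira's lemma, there are an integer $m\geq1$ and an effective divisor $Z$ on $X$ such that $mL$ is linearly equivalent to $A+Z$ on $X$. The height attached to a vertical divisor is bounded, and the height attached to the closure of $Z$ is non-negative outside $Z$. Hence $h_A\leq m\,h_L+O(1)$ outside $Z$. By Theorem~\ref{thm:main},
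\[
h_A(P)\leq mM\bigl(d(P)+N^{(1)}_D(P)\bigr)+O\bigl(\sqrt{h_A(P)}\bigr),
\]
and the assertion follows from the elementary fact above.

(2) Let $\kappa$ be a K\"ahler class of finite norm on the fibre $F$. We use two theorems of Deligne \cite[4.1.1 and 4.2.6]{Del71}: the monodromy representation on $H^2(F,\R)$ is semisimple, and every invariant class is the restriction of a class on $\cX$.

Write $\kappa=\kappa_0+\kappa'$, where $\kappa_0$ is invariant and $\kappa'$ lies in the sum of the non-trivial irreducible summands. Monodromy acts through diffeomorphisms of $F$, so the classes of finite norm form a subrepresentation. It follows that $\kappa_0$ has finite norm. Choose $\alpha\in H^2(\cX,\R)$ restricting to $\kappa_0$. Numerical and homological equivalence coincide for curves on $\cX$, with rational coefficients. So there is an $\R$-divisor $L$ on $\cX$ which has the same degree as $\alpha$ on every curve.

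Choose $\eta>0$ such that $\kappa-2\eta\,c_1(A)|_F$ is still K\"ahler. Let $Y\subset X$ be an integral curve over $K$. Its closure in $\cX$ cuts out on $F$ an effective $1$-cycle $Y_F$. The homology class of $Y_F$ is invariant under monodromy, so it pairs trivially with $\kappa'$. Therefore
\[
(L-2\eta A)\cdot Y=\bigl\langle\kappa-2\eta\,c_1(A),[Y_F]\bigr\rangle\geq0.
\]
Thus $L-2\eta A$ is nef on $X$, and $L-\eta A$ is ample on $X$. The height attached to an ample $\R$-divisor class is bounded below, so
\[
h_\alpha=h_L\geq\eta\,h_A-O(1)\qquad\text{on }X(\overline K).
\]
We conclude as in (1), using Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
By Example~\ref{ex:curves}, Theorem~\ref{thm:main} applies with $M=1$ to any extension of $K_X+D$ to $\cX$. It gives
\[
h_{K_X+D}(P)\leq d(P)+N_D^{(1)}(P)+O\bigl(\sqrt{h_A(P)}\bigr).
\]
Since $K_X+D$ is ample, $h_A\leq C'(h_{K_X+D}+C')$ for some constant $C'$. By the elementary fact above, $h_A(P)=O(d(P)+N_D^{(1)}(P)+1)$. We substitute this into the error term.
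\end{proof}

\section{A Second Main Theorem for classes of finite norm}\label{sec:SMT}

In this section $Y$ is a complex projective manifold, $E\subset Y$ is a simple normal crossing divisor, and $\omega_A$ is a K\"ahler form in the class of an ample line bundle $A$. Let $f$ be a holomorphic map from a neighbourhood of $\{|z|\geq1\}\subset\C$ to $Y$, with image not contained in $E$. Let $n(t)$ be the number of points of $f^{-1}(E)$ in $\{1\leq|z|\leq t\}$. For a closed $2$-form $\omega$ we set
\[
T_\omega(r)=\int_1^r\Bigl(\int_{1\leq|z|\leq t}f^*\omega\Bigr)\frac{dt}t,\qquad
N^{(1)}(r)=\int_1^rn(t)\,\frac{dt}t,\qquad
\tau(r)=T_{\omega_A}(r)+\log r.
\]

\begin{theorem}\label{thm:SMT}
Suppose that $M=\|[\omega]\|_E<\infty$. Then, as $r\to\infty$ outside a set of finite logarithmic measure,
\[
|T_\omega(r)|\leq M\,N^{(1)}(r)+O\Bigl(\sqrt{\tau(r)\log\tau(r)}+\log r\Bigr).
\]
Suppose in addition that $[\omega]$ is the class of a big line bundle. Then there is a proper algebraic subset $Z\subset Y$ such that every holomorphic map from a punctured disc to $Y\setminus E$, with image not contained in $Z$, extends across the puncture as a map to $Y$.
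\end{theorem}

\begin{proof}
After moving the inner circle slightly, which changes all terms by $O(\log r)$, we may assume that its image misses $E$. Let $a(t)$ be the $\omega_A$-area of $f$ on $\{1\leq|z|\leq t\}$, and let $\ell(t)$ be the length of $f$ on $|z|=t$. For all $t$ outside a discrete set, Theorem~\ref{thm:isoperimetric} applied to the annulus gives
\[
\Bigl|\int_{1\leq|z|\leq t}f^*\omega\Bigr|\leq M\,n(t)+C\bigl(\ell(t)+\ell(1)\bigr).
\]
The Cauchy--Schwarz inequality gives $\ell(t)^2\leq2\pi t\,a'(t)$. A second application of it yields
\[
\int_1^r\ell(t)\,\frac{dt}t\leq\Bigl(2\pi\int_1^r\frac{a'(t)}{1+a(t)}\,dt\Bigr)^{1/2}\Bigl(\int_1^r(1+a(t))\,\frac{dt}t\Bigr)^{1/2}
=\sqrt{2\pi\,\tau(r)\log(1+a(r))}.
\]
Now $1+a(r)=r\tau'(r)$. This is at most $\tau(r)^2$ outside a set of finite logarithmic measure, because $\int^\infty d\tau/\tau^2$ converges. The first assertion follows.

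For the second assertion, let $L$ be the big line bundle. Choose $m\geq1$ and an effective divisor $Z$ linearly equivalent to $mL-A$. We place the puncture at $\infty$. If the image of $f$ is not contained in $Z$, Jensen's formula gives $T_{\omega_A}\leq m\,T_\omega+O(\log r)$. If $f$ also omits $E$, the first assertion shows that $\tau(r)=O(\log r)$ along a sequence $r\to\infty$.

Since $T_{\omega_A}(r)\geq a(t)\log(r/t)$ for $t\leq r$, the function $a$ is bounded. A holomorphic map of finite area from a punctured disc to a projective manifold extends across the puncture.
\end{proof}

\end{document}
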